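\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\up}[1]{\lceil #1\rceil}
\newcommand{\down}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\title[Koll\'ar's rationalification conjecture]{Koll\'ar's rationalification conjecture
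holds for threefolds and fails in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every variety has a Macaulayfication that is an isomorphism over its Cohen--Macaulay
locus. Koll\'ar conjectured the analogous statement for rational singularities. We prove
the conjecture for complex threefolds and disprove it in every dimension at least four.
The counterexamples are varieties with rational singularities that have no
compactification with rational, or even Du Bois, singularities. Each has a local ring
that occurs on no complete variety with rational singularities.
\end{abstract}
\maketitle

\section{Introduction}

Varieties are integral, separated and of finite type over $\C$.

Kawasaki constructed Cohen--Macaulay birational models \cite{Ka1} and Cohen--Macaulay
Rees algebras \cite{Ka2}. Cutkosky and H\`a \cite{CH} asked when a projective variety
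has an \emph{arithmetic Macaulayfication}, that is, a modification with a Cohen--Macaulay
homogeneous coordinate ring. They gave a complete answer for varieties with rational
singularities \cite[Theorem 1.3, Remark 1.4]{CH}. \v{C}esnavi\v{c}ius \cite{Ce}
constructed Macaulayfications that are isomorphisms over the Cohen--Macaulay locus, and
MacBrough \cite{Ma} recently constructed normal Macaulayfications.

In characteristic zero, resolution of singularities provides good models, but it does not
preserve the locus where the singularities are already good. For rational singularities
the problem of preserving this locus is the following conjecture, recorded by Berquist
\cite{Be}.

\begin{conj}[Koll\'ar]
Let $X$ be a variety and $U\subset X$ a dense open subset with rational singularities.
Then there is a proper birational morphism $Y\to X$, an isomorphism over $U$, such that
$Y$ has rational singularities.
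\end{conj}

Such a $Y$ is called a \emph{rationalification}. The conjecture is immediate in dimension
at most two. It holds when $U$ has canonical singularities, by the existence of relative
canonical models \cite{BCHM}. DeVleming and Stapleton \cite[\S3]{DS} studied the problem
for cones. Berquist notes that it is open already for a normal threefold that has
rational singularities along a curve except at one point. We decide the conjecture in
every dimension.

\begin{main}\label{A}
The conjecture holds if $\dim X\le3$, and $Y\to X$ can be chosen projective.
\end{main}

\begin{main}\label{B}
For every $n\ge4$ there are a normal quasi-projective $n$-fold $X$, a dense open subset
$U\subset X$ with rational singularities, and a point $\eta\in U$ of codimension three,
with the following properties.
\begin{enumerate}
\item No proper birational morphism $Y\to X$ from a variety with rational singularities
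is an isomorphism over a neighbourhood of $\eta$.
\item The $\C$-algebra $\cO_{U,\eta}$ is not a local ring of any complete variety with
rational singularities.
\item $U$ is not an open subset of any complete variety with Du Bois singularities.
\end{enumerate}
For $n=4$, the variety $X$ has exactly one non-rational point.
\end{main}

Rational singularities are Du Bois \cite{Kov}. In (3) the compactification is not assumed
to be normal or Cohen--Macaulay. By contrast, $U$ has a Cohen--Macaulay compactification
by \cite{Ce}.

\begin{maincor}
\begin{enumerate}
\item Every threefold with rational singularities has a compactification with rational
singularities. It can be chosen projective if the threefold is quasi-projective.
\item A projective threefold $X$ has an arithmetic Macaulayfication with rational
singularities that is an isomorphism over the rational locus of $X$ if and only if
$H^1(\widetilde X,\cO)=H^2(\widetilde X,\cO)=0$ for a resolution $\widetilde X$.
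\end{enumerate}
\end{maincor}

Indeed, (1) is Theorem \ref{A} applied to any compactification. For (2), a projective
model $Y$ with rational singularities is Cohen--Macaulay and has
$H^i(Y,\cO)=H^i(\widetilde X,\cO)$, so \cite[Lemma 1.1]{CH} applies.

\subsection*{Methods}
The fourfold in Theorem \ref{B} is a one-parameter family of projective cones, in the
sense of Demazure \cite{Dem}. The general cone has rational singularities and no
holomorphic $3$-forms. On the special cone, the canonical bundle is globally generated
away from the vertex. Its sections give a Mittag-Leffler problem on every model of the
family. On a model with rational singularities this problem would be solvable, and the
solution would be a $3$-form on the general cone.

For Theorem \ref{A} we blow up a valuation-theoretic ideal plus a high power of the
boundary ideal. A high power of the boundary is also used in \cite{Ce}. The main
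difficulty is to choose the weights of the valuations so that all associated graded pieces
have no $H^1$. We show that any choice of weights works on at least one curve in a certain
tree, and deduce that some choice works on all of them. The first step is in the spirit of
Laufer's computation sequences \cite{La}. The second was suggested by the gluing of slopes
for L-space graph manifolds \cite{HRRW,Ne}, although no result of that theory is used.

Section \ref{counter} proves Theorem \ref{B}. Sections \ref{model}--\ref{proofA} prove
Theorem \ref{A}. The two parts are independent, also in notation.

\section{The counterexample}\label{counter}

\subsection{Construction}
Let $\overline T$ be an elliptic curve, $T$ an affine neighbourhood of a point $o$, and
$t\in\cO(T)$ a function with divisor $o$. Put $T^*=T\setminus\{o\}$. We shrink $T$ around
$o$ whenever convenient. Subscripts $T$ and $T^*$ denote preimages.

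Let $p_1,\dots,p_{12}$ be the base points of a general pencil of curves of bidegree
$(2,3)$ on $\PP^1\times\PP^1$. They lie in an affine chart $\C^2$. Since
$h^0(\cO(2,3))=12$, we can choose $v_j\in\C^2$ such that the points $p_j+v_j$ lie on no
curve of bidegree $(2,3)$. After shrinking $T$, the twelve sections $p_j+t^2v_j$ of
$\PP^1\times\PP^1\times T$ are disjoint, and they impose independent conditions on
$\cO(2,3)$ over each point of $T^*$.

Let $V\to T$ be the blow-up of these sections. Let $D$ be the pull-back of a divisor of
bidegree $(2,3)$ minus the twelve exceptional divisors. Then
\begin{gather}
H^i(V_c,\cO(D))=0\quad\text{for all $i$ and all $c\in T^*$},\label{acyclic}\\
\cO_V(D)/t^2\cO_V(D)\ \text{ is globally generated.}\label{gg}
\end{gather}
The second statement holds because the family is constant modulo $t^2$ and the pencil has
no base points on $V_o$.

Put $L=K_V-D$. Choose a divisor $H$ so ample that $|H-2L|$ has a smooth member $B$ and
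\[
H^i(V,\cO(kH))=H^i(V,\cO(L+kH))=0\qquad(i>0,\ k>0).
\]
The line bundles $\cS_m=\cO_V(mL+\down{m/2}B)$ form a $\Z$-graded algebra, with
$\cS_{2k}\cong\cO(kH)$ and $\cS_{2k+1}\cong\cO(L+kH)$. Set
\[
X^+=\Spec_V\bigoplus_{m\ge0}\cS_m,\qquad X^-=\Spec_V\bigoplus_{m\le0}\cS_m,\qquad
R=\bigoplus_{m\ge0}H^0(V,\cS_m).
\]
If $b$ is a local equation of $B$, then locally over $V$
\[
X^+=\{x^2=by\},\qquad X^-=\{u^2=bv\},
\]
where $x,y,u,v$ have degrees $1,2,-1,-2$. Thus $X^\pm$ have only transversal $A_1$
singularities, which are Gorenstein and canonical.

Let $X=\Proj R[w]$ with $\deg w=1$. This is a normal fourfold, projective over $T$ and
birational to $\PP^3\times T$ over $T$. It is the union of $\Spec R$ and $X^-$, and
$X\setminus X^-$ is the curve of vertices $C=\Spec R_0\cong T$. Let $U=X_{T^*}$ and let
$\eta$ be the generic point of $C$.

\begin{lemma}\label{props}
\begin{enumerate}
\item $X$ has rational singularities away from the point of $C$ over $o$.
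\item $\omega_{X^-}$ is isomorphic to the pull-back of $\cO_V(D)$.
\item A rational top-degree form with no pole along any prime divisor of $U$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The morphism $X^+\to\Spec R$ is proper and birational. For $i>0$ we have
$H^i(X^+,\cO)=\bigoplus_{m\ge0}H^i(V,\cS_m)=H^i(V,\cO(L))$. This is supported over $o$, by
\eqref{acyclic} and Serre duality. Since $X^\pm$ have rational singularities, (1) follows.

(2) $X^-$ is a hypersurface in $\Spec_V\Sym(\cS_{-1}\oplus\cS_{-2})$, with ideal sheaf
isomorphic to the pull-back of $\cS_{-1}^{\otimes2}$. By adjunction, $\omega_{X^-}$ is the
pull-back of $\omega_V\otimes\cS_{-2}\otimes\cS_{-1}^{-1}=\cO(K_V-L)=\cO(D)$.

(3) By (1), such a form is regular on a resolution of $U$. The general fibre of the
resolution over $T^*$ is a smooth complete uniruled variety, so the form vanishes.
\end{proof}

For $n>4$, fix an abelian variety $A$ of dimension $n-4$. Replace $V,X,X^-,C,U$ by their
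products with $A$, replace $D$ by its pull-back, and let $\eta$ be the generic point of the
new $C$. Since $\omega_A$ is trivial, \eqref{gg} and Lemma \ref{props}(2),(3) remain true.
The variety $U$ still has rational singularities.

\subsection{A polar part on every model}

\begin{lemma}\label{polar}
Let $W^\circ$ be a smooth variety over $\overline T$ whose fibre $F$ over $o$ is nonempty.
Let $q\colon W^\circ_T\to V$ be a $T$-morphism whose restriction over $T^*$ lifts to a
birational morphism $W^\circ_{T^*}\to X^-$. Then there is a section
\[
\xi\in H^0\bigl(W^\circ,\omega(2F)/\omega\bigr)
\]
whose image in $\omega(2F)/\omega(F)$ is nonzero.
\end{lemma}

\begin{proof}
The coordinates $u,v$ pull back to rational sections of line bundles on $W^\circ_T$, with
poles only along $F$. For $r\gg0$ the sections $t^ru$ and $t^{2r}v$ are regular, and they
still satisfy $u^2=bv$. They define a birational morphism $g\colon W^\circ_T\to X^-$ over
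$V$.

Since $X^-$ is Gorenstein and canonical, pull-back of forms gives a nonzero map
\[
\phi\colon q^*\cO(D)\cong g^*\omega_{X^-}\longrightarrow\omega_{W^\circ_T}.
\]
As $F\ne\emptyset$, there is a largest $N$ such that $t^{-N}\phi$ is regular. Then
$t^{-N-2}\phi$ induces a map $q^*\cO(D)/t^2q^*\cO(D)\to\omega(2F)/\omega$ whose composite
to $\omega(2F)/\omega(F)$ is nonzero. Its source is globally generated by \eqref{gg}, so we
can take for $\xi$ the image of a suitable global section.
\end{proof}

\subsection{Proof of Theorem \ref{B}(1) and (2)}

\begin{prop}\label{norat}
Let $n=4$. There is no variety $Y$ with rational singularities, proper over $T$, with a
birational map to $X$ over $T$ that identifies a local ring $\cO_{Y,\eta'}$ with
$\cO_{X,\eta}$.
\end{prop}

\begin{proof}
Suppose $Y$ exists. The closure $\Sigma$ of $\eta'$ is a curve dominating $T$. Choose a
resolution $\pi\colon W\to Y$ on which the rational maps to $X$ and $V$ are morphisms, and
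put $W^\circ=W\setminus\pi^{-1}(\Sigma)$.

Over the generic point of $T$, the preimages of $\Sigma$ and of $C$ in $W$ coincide: both
consist of the points whose local rings dominate $\cO_{X,\eta}$. After shrinking $T$ they
coincide over $T^*$. Then $W^\circ_{T^*}\to X^-_{T^*}=U\setminus C$ is proper and
birational. The fibre of $W^\circ$ over $o$ is nonempty, because $Y_o$ has dimension three.
So Lemma \ref{polar} gives a nonzero $\xi\in H^0(W^\circ,\omega(2F)/\omega)$.

Since $Y$ has rational singularities, $R\pi_*\omega_W=\omega_Y$, and $\omega_Y$ is a
Cohen--Macaulay sheaf. As $\Sigma$ has codimension three,
\[
H^1(W^\circ,\omega)=H^1(Y\setminus\Sigma,\omega_Y)=H^1(Y,\omega_Y)=H^1(W,\omega_W).
\]
The last group equals $H^1(\PP^3\times T,\omega)=0$, as one sees on a common resolution of
$W$ and $\PP^3\times T$. Hence $\xi$ lifts to a nonzero section of $\omega(2F)$ on
$W^\circ$. This form has no pole along any prime divisor of $U$, contradicting
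Lemma \ref{props}(3).
\end{proof}

A variety $Y$ violating Theorem \ref{B}(1) is proper over $T\times A$, where $A$ is a point
if $n=4$. Its general fibre over $A$ has rational singularities and contradicts
Proposition \ref{norat}. This proves (1). For $n=4$ it also shows that the point excluded in
Lemma \ref{props}(1) is not rational.

A variety $Y$ violating (2) is birational to $X$, so it has a rational map to the abelian
variety $\overline T\times A$. It is standard that this map is a morphism. Indeed, take a
resolution $\pi\colon W\to Y$ on which the map is defined. The exponential sequence and
$R^1\pi_*\cO_W=0$ give $R^1\pi_*\Z=0$. So on each fibre of $\pi$ the map lifts to the
universal cover of $\overline T\times A$, and is therefore constant. Now the general fibre
of $Y_T\to A$ again contradicts Proposition \ref{norat}. \qed

\subsection{Proof of Theorem \ref{B}(3)}
Suppose $U$ is open in a complete Du Bois variety $Y$. Let $\Sigma$ be the closure of
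$C\cap U$ in $Y$, and let $U_0$ be the smooth locus of $U\setminus C$. Choose a resolution
$\pi\colon W\to Y$ that is an isomorphism over $U_0$, such that $\Delta=W\setminus U_0$ is a
simple normal crossing divisor and $W\to\overline T$ and $W_T\to V$ are morphisms. Since
$U$ is proper over $T^*$, we have $W_{T^*}=\pi^{-1}(U)$. Put
$W^\circ=W\setminus\pi^{-1}(\Sigma)$.

Let $Y^\nu$ be the normalization of $Y$. The fibres of $W\to Y^\nu$ are connected and have
finite image in $\overline T$, so $Y^\nu\to\overline T$ is a morphism. Its fibre over $o$
has codimension one and does not map into $\Sigma$. Thus the fibre $F$ of $W^\circ$ over $o$
is nonempty, and Lemma \ref{polar} provides a section $\xi$. Let
$\delta\xi\in H^1(W^\circ,\omega)$ be its coboundary. It restricts to zero on $U_0$.

We claim that $\delta\xi$ maps to zero in $H^1(W^\circ,\omega(\Delta))$. By
\cite[4.11]{DB} there is an exact triangle
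\[
\cO_Y=\underline\Omega^0_Y\longrightarrow
R\pi_*\cO_W\oplus\underline\Omega^0_{Y\setminus U_0}\longrightarrow R\pi_*\cO_\Delta .
\]
Hence the natural map $R\pi_*\cO_W(-\Delta)\to R\pi_*\cO_W$ factors through $\cO_Y$.
Dually, the natural map $R\pi_*\omega_W\to R\pi_*\omega_W(\Delta)$ factors through
$\mathcal K=\omega_Y^\bullet[-n]$.

The degree $i$ term of the residual complex representing $\mathcal K$ is a sum of injective
hulls of points of codimension $i$. So $H^i_\Sigma(Y,\mathcal K)=0$ for $i\le2$, and
$H^1(Y,\mathcal K)=H^1(Y\setminus\Sigma,\mathcal K)$. It follows that the image of
$\delta\xi$ in $H^1(W^\circ,\omega(\Delta))$ extends to a class
$\zeta\in H^1(W,\omega_W(\Delta))$. We have $\zeta|_{U_0}=0$.

By Deligne's degeneration theorem \cite[3.2.13]{De}, the map
$H^1(W,\Omega^n_W(\log\Delta))\to H^{n+1}(U_0,\C)$ is injective, and it factors through
$H^1(U_0,\omega)$. (This is the injectivity argument of \cite{EV,Am}.) Thus $\zeta=0$,
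proving the claim.

By the claim, the image of $\xi$ in $\omega(\Delta+2F)/\omega(\Delta)$ lifts to a section of
$\omega(\Delta+2F)$ on $W^\circ$. This form is regular on $U_0$, so it is zero by
Lemma \ref{props}(3). Hence the local representatives of $\xi$ lie in
$\omega(\Delta)\cap\omega(2F)\subset\omega(F)$. This contradicts the choice of $\xi$. \qed

\section{A model of a threefold}\label{model}

We turn to Theorem \ref{A}. In dimension at most two, normalize and resolve the finitely
many singular points outside $U$. From now on $X$ is a threefold, which we may assume
normal. We shall obtain $Y$ by normalized blow-ups with centres over $X\setminus U$. We may
therefore delete finitely many closed points of $U$ from both $U$ and $X$.

\begin{lemma}\label{dlt}
After such deletions and blow-ups, $X\setminus U$ is the support of an effective Cartier
divisor $\partial$, and there is a projective birational morphism $\pi\colon Z\to X$ with
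the following properties. Put $F=\pi^*\partial$, let $E$ be the sum of the exceptional prime
divisors not contained in $F$, and put $\Delta=E+F_{\mathrm{red}}$.
\begin{enumerate}
\item $Z$ is $\Q$-factorial, $(Z,\Delta)$ is dlt, and $K_Z+\Delta$ is $\pi$-nef.
\item There is an effective Cartier divisor $A$ with $E\subset\Supp A\subset\Delta$ such
that $\cO_Z(-A)$ is $\pi$-ample and $\pi$-generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose prime divisors $H_1,\dots,H_k$ on $X$ whose strict transforms, together with the
exceptional divisors, span $N^1(\widetilde X/X)_\Q$ for one projective resolution
$\widetilde X$. The same then holds for every $\Q$-factorial projective birational model
over $X$. To see this, pass to a common resolution and push forward, using the negativity
lemma.

Two-dimensional rational local rings have finite class groups \cite[17.1]{Li}. So, after
deleting finitely many points, there is $q>0$ such that each $qH_j$ is Cartier on $U$. Blow
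up the ideal of $X\setminus U$ and the ideals $\cO(qH_j)\cdot\cO(-qH_j)$, and normalize. On
the new $X$, the boundary supports an effective Cartier divisor $\partial$, and each
$qH_j|_U$ extends to a Cartier divisor.

Take a projective log resolution of $(X,\partial)$, with boundary the reduced union of the
exceptional divisor and the preimage of $\partial$. The log minimal model program for
threefolds \cite{FA,Sh}, run over $X$, gives $Z$ as in (1).

By the choice of the $H_j$, the components of $\Delta$ span $N^1(Z/X)_\Q$. So some divisor
$-A$ supported on $\Delta$ is $\pi$-ample. By the negativity lemma over $U$, the divisor $A$
has positive coefficients along $E$. Adding a multiple of $F$ and passing to a multiple
gives (2).
\end{proof}

The variety $Z$ has rational singularities \cite[5.22]{KM}. Along $E\cap F$ it has the
following standard analytic description.

\begin{lemma}\label{local}
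At a point $p\in E\cap F$, one of the following holds.
\begin{enumerate}
\item Three components of $\Delta$ pass through $p$, and $(Z,\Delta)$ has simple normal
crossings at $p$.
\item Two components pass through $p$, and $(Z,p)\cong(\C^3,0)/\mu_q$. Here $\mu_q$ acts
with weights $(w_1,w_2,1)$, freely in codimension one, so $\gcd(w_1,w_2,q)=1$. The divisors
$E$ and $F_{\mathrm{red}}$ are the images of $z_1=0$ and $z_2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Intersections of boundary components of a dlt pair are disjoint unions of normal varieties,
and the pair has simple normal crossings at their generic points \cite[4.16]{Ko}. This gives
(1) if at least three components pass through $p$.

If there are two, take the abelian cover of the germ associated with the finite subgroup of
the class group that they generate. It is \'etale over the smooth locus. The pair upstairs
is dlt \cite[5.20]{KM}, so the cover is Cohen--Macaulay, and both divisors become Cartier.
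Their intersection is a Cohen--Macaulay and generically reduced curve. It is therefore
reduced, and hence smooth by the first sentence. So the cover is smooth, and the divisors
are $z_1=0$ and $z_2=0$ in coordinates that diagonalize the group. The group acts freely at
a general point of the $z_3$-axis, since $Z$ is smooth at the image of such a point. So it
is cyclic and acts faithfully on $z_3$.
\end{proof}

In case (1) the reduced curve $E\cap F$ has a node at $p$. We call it an \emph{$E$-node} or
an \emph{$F$-node} according as two of the three components belong to $E$ or to $F$. In case
(2) the curve is smooth at $p$, and we write $q_p=q$. We have $q_p=1$ for all but finitely
many such $p$. In both cases $(Z,p)$ is the germ of an affine toric variety at its fixed
point, and $\Delta$ is torus invariant.

\section{The choice of weights}\label{weights}

The set $\pi(E)$ has dimension at most one and meets $\partial$ in finitely many points. Fix
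a connected component $\Gamma$ of the reduced curve $E\cap F$. It is a projective nodal
curve, contracted by $\pi$ to a point $x$. Let $t$ be a local equation of $\partial$ at $x$.

In this section we work on the analytic germ of $Z$ along $\Gamma$. Write $E=\sum E_i$ and
$F=\sum l_aF_a$ as sums of irreducible germs. The curves $E_i\cap\Gamma$ are the pieces
obtained by cutting $\Gamma$ at its $E$-nodes, and the curves $F_a\cap\Gamma$ are the pieces
obtained by cutting at its $F$-nodes. The function $t$ maps $E$ properly onto a small disc.

For an $\R$-divisor $D$ supported on $\Delta$, let $E_D$ and $F_D$ be the reduced sums of
those $E_i$ and $F_a$, respectively, along which $D$ has an integer coefficient. Put
\[
G(D)=\cO_Z(-\up D)/\cO_Z(-\up D-E_D).
\]
The function $t$ is a nonzerodivisor on $G(D)$. A \emph{weight} is an $\R$-divisor
\[
M=\sum m_iE_i+\sum c_al_aF_a\qquad\text{with all }m_i>0.
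\]
This section proves the following statement.

\begin{prop}\label{key}
There is a Cartier weight $M$, of negative degree on every component of $\Gamma$, such that
\[
H^1\bigl(\Gamma,G(D)/tG(D)\bigr)=0\qquad\text{for all }D=sM+rF,\quad s\ge0,\ r\in\R.
\]
\end{prop}

\subsection{Graded pieces}
The sheaves $G(D+rF)$, $0\le r\le1$, form a finite decreasing filtration from $G(D)$ to
$tG(D)$. Its graded pieces are the sheaves $Q(D+rF)$, $0\le r<1$, where
\[
Q(D)=\cO_Z(-\up D)\big/\bigl(\cO_Z(-\up D-E_D)+\cO_Z(-\up D-F_D)\bigr).
\]

The sheaf $Q(D)$ is a line bundle on the reduced curve $\Gamma_D=E_D\cap F_D\subset\Gamma$.
This is clear where $Z$ is smooth. At a point $p\in\Gamma_D$ as in Lemma \ref{local}(2),
write $D=nE_i+n'F_a$ locally. Then $Q(D)$ is the module of invariants in
$z_1^nz_2^{n'}\C\{z_3\}$. It is freely generated over $\C\{z_3^q\}$ by
$z_1^nz_2^{n'}z_3^{q\theta_p(D)}$, where $\theta_p(D)\in[0,1)$ is the fractional part of
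$-(nw_1+n'w_2)/q$.

Let $\Gamma_\alpha$ be the irreducible components of $\Gamma$. They are smooth. Comparing a
power of $Q(D)$ with a Cartier multiple of $-\up D$ shows that the degree of $Q(D)$ on
$\Gamma_\alpha\subset\Gamma_D$ is
\begin{equation}\label{degree}
d_\alpha(D)=-\up D\cdot\Gamma_\alpha-\sum_p\theta_p(D).
\end{equation}
Here and below $p$ runs over the points of $\Gamma_\alpha$ that are not nodes of $\Gamma$.
The largest subsheaf of $Q(D)$ supported on $\Gamma_\alpha$ is a line bundle on
$\Gamma_\alpha$ of degree
\[
d^-_\alpha(D)=d_\alpha(D)-\#\{\text{nodes of $\Gamma_D$ on $\Gamma_\alpha$}\}.
\]

\subsection{Consequences of the rationality of $U$}
Consider the generic point of a curve in $\pi(E)$. There $R^1\pi_*\cO_Z=0$, because $U$ and
$Z$ have rational singularities. Also $\cO_X\to\pi_*\cO_E$ is surjective there, because the
fibre of $E$ is reduced and geometrically connected. Hence $R^1\pi_*\cO_Z(-E)=0$ there. The
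fibre of $\pi$ has dimension one, so $R^1\pi_*$ is right exact near this point. Since $t$ is
finite on the germ of $\pi(E)$ at $x$, we obtain, after shrinking the disc:
\begin{equation}\label{generic}
\begin{gathered}
\text{if $\mathcal F$ is a coherent quotient of $\cO_Z$ or $\cO_Z(-E)$ supported on $E$,}\\
\text{then $R^1t_*\mathcal F=0$ on the punctured disc.}
\end{gathered}
\end{equation}

Let $e$ be a common multiple of the $l_a$ and put $\tau=t^{1/e}$. The normalization of
$Z[\tau]$ has structure sheaf $\bigoplus_{j=0}^{e-1}\cO_Z(-\up{jF/e})\tau^{-j}$. Let
$\widetilde E$ be the reduced preimage of $E$ in it, and let $\widetilde\Gamma$ be the
subspace of $\widetilde E$ defined by $\tau=0$. Then
\begin{equation}\label{cover}
\cO_{\widetilde E}=\bigoplus_{j=0}^{e-1}G(jF/e),\qquad
\cO_{\widetilde\Gamma}=\bigoplus_{j=0}^{e-1}Q(jF/e).
\end{equation}
The group $\mu_e$ acts on $\widetilde\Gamma$ with quotient $\Gamma$.

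\begin{lemma}\label{forest}
$\widetilde\Gamma$ is a disjoint union of trees of smooth rational curves, and $\Gamma$ is a
tree of smooth rational curves. Moreover $H^1(Q(rF))=0$ for all $r\in\R$.
\end{lemma}

\begin{proof}
The curve $\widetilde\Gamma$ is reduced and nodal, by the usual computation of semistable
reduction. Over an $F$-node we normalize $\tau^e=z_2^lz_3^{l'}$, and the branches have the
form $uv=\tau^k$ with $z_1$ a free variable. Over the other points we normalize
$\tau^e=z_2^l$, and the branches have the form $z_2=\mathrm{const}\cdot\tau^{e/l}$. At a
quotient point we then take $\mu_q$-invariants.

The map $\tau$ from $\widetilde E$ to a disc is proper and flat. Functions on its central
fibre $\widetilde\Gamma$ are locally constant, so they extend to the germ $\widetilde E$.
Hence $R^1\tau_*\cO_{\widetilde E}$ has no torsion at the origin. It vanishes on the
punctured disc by \eqref{generic}, so it is zero. Therefore
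$H^1(\cO_{\widetilde\Gamma})=0$. All the assertions follow from \eqref{cover}, since
$Q(0)=\cO_\Gamma$, $Q(D+F)\cong Q(D)$, and $Q(rF)=0$ unless $er\in\Z$.
\end{proof}

We identify the indices $\alpha$ with the vertices of the dual tree of $\Gamma$. We write
$\beta\sim\alpha$ for adjacency and $\nu_\alpha$ for the valency of $\alpha$. Adjunction in
the charts of Lemma \ref{local}, together with Lemma \ref{dlt}(1), gives
\begin{equation}\label{nef}
-2+\nu_\alpha+\sum_p\Bigl(1-\frac1{q_p}\Bigr)=(K_Z+\Delta)\cdot\Gamma_\alpha\ge0.
\end{equation}

For a weight $M$ and $s>0$, put
\[
\cQ_s=\bigoplus_{0\le r<1}Q(sM+rF).
\]
Only finitely many summands are nonzero, and $\cQ_s=0$ unless some $sm_i$ is an integer.

\begin{lemma}\label{euler}
The sum $h(s)=\sum_{0<s'\le s}\chi(\cQ_{s'})$ is nonnegative for all $s$ and positive for
$s\gg0$.
\end{lemma}

\begin{proof}
We have
\[
\chi(\cQ_s)=\chi\bigl(G(sM)/tG(sM)\bigr)=\rank t_*G(sM)-\rank R^1t_*G(sM).
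\]
Away from $F$, the sheaves $G(s'M)$ with $0<s'\le s$ are the graded pieces of a filtration of
\[
\mathcal F_s=\cO_Z(-E)\big/\cO_Z\bigl(-\textstyle\sum(\down{sm_i}+1)E_i\bigr).
\]
By \eqref{generic}, $h(s)=\rank t_*\mathcal F_s\ge0$. A nonzero function on $X$ near $x$ that
vanishes on $\pi(E)$ gives a non-torsion section of $t_*\mathcal F_s$ for $s\gg0$.
\end{proof}

\subsection{Good vertices}
Fix a weight $M$ and a component $\Gamma_\alpha\subset E_i\cap F_a$. For $\beta\sim\alpha$,
let $S_{\alpha\beta}$ be the third component of $\Delta$ through the node
$\Gamma_\alpha\cap\Gamma_\beta$, and let $D_{\alpha\beta}$ denote the coefficient of a
divisor $D$ along it. Define the \emph{slope}
\[
\rho_{\alpha\beta}=
\begin{cases}
\log(m_j/m_i)&\text{if }S_{\alpha\beta}=E_j,\\
(c_b-c_a)/m_i&\text{if }S_{\alpha\beta}=F_b.
\end{cases}
\]
Then $\rho_{\beta\alpha}=-\rho_{\alpha\beta}$. Since $\Gamma$ is a tree, every antisymmetric
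system of real slopes comes from a weight: solve first for the $m_i$ and then for the $c_a$.

Let $\Lambda_\alpha$ be the group of divisors $D=sM+rF$, with $s,r\in\R$, whose coefficients
$n,n'$ along $E_i,F_a$ are integers. Equivalently, $\Gamma_\alpha\subset\Gamma_D$. The pair
$(n,n')$ identifies $\Lambda_\alpha$ with $\Z^2$. We call $s=n/m_i$ the \emph{level} of $D$.
In the two cases above,
\begin{equation}\label{coeff}
D_{\alpha\beta}=n\exp(\rho_{\alpha\beta}),\qquad\text{respectively}\qquad
D_{\alpha\beta}=l_b\Bigl(\frac{n'}{l_a}+n\rho_{\alpha\beta}\Bigr).
\end{equation}
Put $\delta_\alpha=-M\cdot\Gamma_\alpha/m_i$. Since $F\cdot\Gamma_\alpha=0$,
\begin{equation}\label{delta}
n\delta_\alpha=-D\cdot\Gamma_\alpha
=-(nE_i+n'F_a)\cdot\Gamma_\alpha-\sum_{\beta\sim\alpha}D_{\alpha\beta}.
\end{equation}
Formula \eqref{degree} becomes
\begin{align}
d_\alpha(D)&=n\delta_\alpha-\sum_p\theta_p(D)
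 -\sum_{\beta\sim\alpha}\bigl(\up{D_{\alpha\beta}}-D_{\alpha\beta}\bigr),\label{d}\\
d^-_\alpha(D)&=n\delta_\alpha-\sum_p\theta_p(D)
 -\sum_{\beta\sim\alpha}\bigl(\down{D_{\alpha\beta}}+1-D_{\alpha\beta}\bigr).\label{dminus}
\end{align}
Each $\theta_p$ is subadditive, and $\down{y+y'}\le\down y+\up{y'}$. Hence
\begin{equation}\label{super}
d^-_\alpha(D+D')\ge d^-_\alpha(D)+d_\alpha(D')\qquad(D,D'\in\Lambda_\alpha).
\end{equation}

Call $\alpha$ \emph{good} for $M$ if $\delta_\alpha>0$ and $d^-_\alpha(D)\ge-1$ for every
$D\in\Lambda_\alpha$ of positive level.

\begin{lemma}\label{open}
Whether $\alpha$ is good depends only on $(\rho_{\alpha\beta})_{\beta\sim\alpha}$. The set
$\mathcal G_\alpha\subset\R^{\nu_\alpha}$ of slopes for which $\alpha$ is good is open, is
preserved by decreasing coordinates, and contains no line parallel to a coordinate axis.
\end{lemma}

\begin{proof}
By \eqref{coeff} and \eqref{delta} with $(n,n')=(1,0)$, the number $\delta_\alpha$ is a
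continuous decreasing function of these slopes. It tends to $-\infty$ when one slope tends to
$+\infty$ and the others are fixed.

For fixed $(n,n')$ with $n>0$, the integer $d^-_\alpha(D)$ is a constant minus
$\sum_\beta\down{D_{\alpha\beta}}$. It is thus a nonincreasing, lower semicontinuous function
of the slopes.

It remains to see that, near a point with $\delta_\alpha>0$, only finitely many $(n,n')$
matter. This holds because $d^-_\alpha(D+F)=d^-_\alpha(D)$, and because
$d^-_\alpha(D)\ge n\delta_\alpha-\mathrm{const}$ by \eqref{dminus}.
\end{proof}

\begin{lemma}\label{one}
Every weight has a good vertex.
\end{lemma}

\begin{proof}
\emph{Step 1: the sheaves $\cQ_s$ on $\widetilde\Gamma$.}
By \eqref{cover}, multiplication makes $\cQ_s$ a coherent sheaf on $\widetilde\Gamma$; here
we identify $Q(D+F)$ with $Q(D)$ by means of $t$. It is a direct sum of $\Z/e$-graded
modules, so it admits a $\mu_e$-equivariant structure. It has no sections with finite support.
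On a component above $\Gamma_\alpha\subset E_i$, it has rank one if $sm_i\in\Z$, being
generated at a general point by a monomial $z_1^nz_2^{n'}$. Otherwise it has rank zero there.

At a node, a torsion-free module of rank at most one on each branch is either free or a
direct sum of modules supported on the branches. So by Lemma \ref{forest}, $\cQ_s$ is a direct
sum of line bundles on subtrees of $\widetilde\Gamma$, no two of which share a component. For a
component $\gamma$ of one of these subtrees, let $d_\gamma(s)$ be the degree of the line
bundle on $\gamma$, and let $\nu_\gamma(s)$ be the valency of $\gamma$ in the subtree. By
equivariance, these numbers depend only on $s$ and the image $\Gamma_\alpha$ of $\gamma$.

Consider the largest torsion-free quotient and the largest subsheaf of $\cQ_s$ supported over
$\Gamma_\alpha$. They have degrees $d_\gamma(s)$ and $d_\gamma(s)-\nu_\gamma(s)$ on each
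$\gamma$ above $\Gamma_\alpha$. Their direct images on $\Gamma_\alpha\cong\PP^1$ are
$\bigoplus_D\cO(d_\alpha(D))$ and $\bigoplus_D\cO(d^-_\alpha(D))$, where $D$ runs over the
elements of level $s$ in $\Lambda_\alpha/\Z F$. Taking $H^0$ of the first and $H^1$ of the
second gives:
\begin{enumerate}
\item[(a)] if $d_\gamma(s)\ge0$, then $d_\alpha(D)\ge0$ for some $D\in\Lambda_\alpha$ of
level $s$;
\item[(b)] if $d_\gamma(s)\ge\nu_\gamma(s)-1$, then $d^-_\alpha(D)\ge-1$ for all
$D\in\Lambda_\alpha$ of level $s$.
\end{enumerate}

\emph{Step 2: choice of the vertex.}
Call a summand \emph{negligible} if it is $\cO(-1)$ on a single $\PP^1$. A line bundle on a
tree whose degrees are all negative has $\chi\le0$, with equality only if it is negligible.
Since $h(s)>0$ for $s\gg0$, there is a least $s_0>0$ at which some $d_\gamma(s_0)$ is
nonnegative. Since $h\ge0$, all summands of $\cQ_s$ with $0<s<s_0$ are negligible, and
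$\chi(\cQ_{s_0})\ge0$.

The sheaf $\cQ_{s_0}$ has non-negligible summands, so one of them has $\chi\ge0$, that is,
total degree at least $-1$. On its tree $\sum_\gamma(\nu_\gamma(s_0)-2)=-2$. Hence some
component $\gamma$ of this tree has $d_\gamma(s_0)\ge\nu_\gamma(s_0)-1$. As the summand is not
negligible, this also gives $d_\gamma(s_0)\ge0$.

Let $\Gamma_\alpha$ be the image of $\gamma$. By (a), some $D_0\in\Lambda_\alpha$ of level
$s_0$ has $d_\alpha(D_0)\ge0$. By (b), $d^-_\alpha\ge-1$ at all levels in $(0,s_0]$. Applying
\eqref{super} repeatedly with $D'=D_0$, we get $d^-_\alpha\ge-1$ at all positive levels.

\emph{Step 3: $\delta_\alpha>0$.}
Suppose not. Then \eqref{d} and $d_\alpha(D_0)\ge0$ force $\delta_\alpha=0$,
$\theta_p(D_0)=0$ for all $p$, and $(D_0)_{\alpha\beta}\in\Z$ for all $\beta$. So
$d^-_\alpha$ is invariant under translation by $D_0$, and $d^-_\alpha\ge-1$ on all of
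$\Lambda_\alpha$.

Put $k(D)=\nu_\alpha+\#\{p:\theta_p(D)\ne0\}$. By \eqref{dminus},
\[
k(D)\le-d^-_\alpha(D)-d^-_\alpha(-D)\le2,\qquad k(0)=-d^-_\alpha(0)\le1.
\]
Modulo $1$, each $\theta_p$ is a homomorphism from $\Lambda_\alpha$ onto
$\frac1{q_p}\Z/\Z$, because $\gcd(w_1,w_2,q_p)=1$. Average $k$ over a finite quotient of
$\Lambda_\alpha$ through which all these homomorphisms factor. This gives
$\nu_\alpha+\sum_p(1-1/q_p)<2$, contradicting \eqref{nef}.
\end{proof}

\begin{lemma}\label{tree}
On a finite tree, let sets $\mathcal G_\alpha\subset\R^{\nu_\alpha}$ with the three properties
of Lemma \ref{open} be given. For an antisymmetric system $\rho$, call $\alpha$ good if
$(\rho_{\alpha\beta})_{\beta\sim\alpha}\in\mathcal G_\alpha$. If every $\rho$ has a good
vertex, then for some $\rho$ all vertices are good.
\end{lemma}

\begin{proof}
We use induction on the number of vertices, the case of one vertex being trivial. Let $\beta$
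be a leaf, adjacent to $\alpha$. Starting from the vertices farthest from $\beta$, choose at
each vertex other than $\beta$ its slope towards $\beta$ so that this vertex is not good. Then
$\beta$ must be good. So $\mathcal G_\beta$ is nonempty, and hence
$\mathcal G_\beta=(-\infty,\lambda)$ for a real number $\lambda$.

Now fix $\rho_{\beta\alpha}=\lambda$, so that $\beta$ is not good. Delete $\beta$, and replace
$\mathcal G_\alpha$ by its slice at $\rho_{\alpha\beta}=-\lambda$. The smaller tree satisfies
the hypotheses, so its slopes can be chosen to make all its vertices good. Finally decrease
$\rho_{\beta\alpha}$ slightly. Then $\beta$ becomes good, and $\alpha$ stays good by openness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemmas \ref{open}--\ref{tree}, the weights for which all vertices are good form a nonempty
open cone. Choose a rational weight in it and pass to a Cartier multiple $M$. Then
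$M\cdot\Gamma_\alpha<0$ for all $\alpha$.

Let $D=sM+rF$. If $s>0$, then $Q(D)$ contains the sheaf
$\bigoplus_{\Gamma_\alpha\subset\Gamma_D}\cO_{\Gamma_\alpha}(d^-_\alpha(D))$ with finite
colength. All these degrees are at least $-1$, so $H^1(Q(D))=0$. For $s=0$ the same vanishing
is part of Lemma \ref{forest}. Finally, $G(D)/tG(D)$ is filtered by sheaves $Q(D+r'F)$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{proofA}

We use the following construction twice, first algebraically and then analytically.

\begin{lemma}\label{rescale}
Let $\pi\colon Z\to X$ be a projective modification of normal varieties or normal complex
spaces. Let $\partial$ be an effective Cartier divisor on $X$ and $F=\pi^*\partial$. Let $A$ be
an effective Cartier divisor on $Z$ such that $\cO(-A)$ is $\pi$-ample and $\pi$-generated, and
let $A^h$ be the part of $A$ whose components are not in $F$. Choose $N$ such that $NF-A$ has
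positive coefficients along all components of $F$. Put
\[
J=\pi_*\cO_Z(-A)+\cO_X(-N\partial).
\]
Let $X'\to X$ and $\mu\colon Z'\to Z$ be the normalized blow-ups of $J$ and $J\cO_Z$, and let
$\pi'\colon Z'\to X'$ be the induced morphism. Write $J\cO_{Z'}=\cO(-P)$ and $A'=\mu^*A-P$.
\begin{enumerate}
\item $\mu$ is an isomorphism outside $A^h\cap F$. The divisor $A'$ is the strict transform of
$A^h$, and it is finite over $Z$.
\item $A'$ is disjoint from the strict transform of $F$, and $A'=\mu^*(A-NF)$ near $\Supp A'$.
\item There is a closed subset $\Sigma\subset X'$, finite over $X$, such that
$\pi'^{-1}(\Sigma)=\Supp A'$ and $\pi'$ is an isomorphism over $X'\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ and $t$ be local equations of $A$ and $\partial$. The ideal $J\cO_Z=(f,t^N)$ is
invertible outside $A^h\cap F$. Locally, $[f:t^N]$ defines a finite map $Z'\to Z\times\PP^1$.
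The effective divisors $A'$ and $N\mu^*F-P$ are the preimages of $[0:1]$ and $[1:0]$. They are
therefore disjoint and finite over $Z$. In particular $A'$ has no $\mu$-exceptional component.
Comparing coefficients along the other divisors gives (1) and (2).

The space $Z$ is the normalized blow-up of $I=\pi_*\cO(-A)$. So $Z'$ is the normalized blow-up
of $X'$ along $I'=I\cO_{X'}\cdot(J\cO_{X'})^{-1}$, and $I'\cO_{Z'}=\cO(-A')$. Let $\Sigma$ be
the zero set of $I'$. If $I=(f_1,\dots,f_k)$ locally, then $\Sigma$ is the preimage of
$X\times[0:\dots:0:1]$ under the finite map
$[f_1:\dots:f_k:t^N]\colon X'\to X\times\PP^k$. This proves (3).
\end{proof}

\subsection*{Step 1: isolating the non-rational points}
Apply Lemma \ref{rescale} to the data of Lemma \ref{dlt}, and put $E'=\Supp A'$.

Let $p\in E\cap F$, and let $\sigma$ be the cone of the toric chart at $p$. An $\R$-divisor $D$
supported on $\Delta$ gives a linear function $\ell_D$ on $\sigma$, whose values at the
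primitive generators of the rays are the coefficients of $D$. Over this chart, $\mu$ is the
toric morphism that subdivides $\sigma$ along $\ell_A=N\ell_F$. Toric varieties have rational
singularities, so $Z'$ has rational singularities.

The divisor $E'$ lies in the affine chart with cone $\sigma\cap\{\ell_A\ge N\ell_F\}$. Its
fibre over $p$ is finite and torus invariant, so it is the fixed point of that chart. Thus
$E'\to E$ is a finite bijection.

By Lemma \ref{rescale}(3), $X'$ has rational singularities outside $\Sigma$. It also has
rational singularities over $U$, where $X'\to X$ is an isomorphism. There remain the points $y$
of $\Sigma$ over $\partial$. There are finitely many, since $\Sigma$ is finite over $\pi(E)$.
For each of them, $\mu$ maps the fibre $\pi'^{-1}(y)$ bijectively onto a connected component
$\Gamma$ of $E\cap F$.

\subsection*{Step 2: the modification at one point}
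Fix $y$ and $\Gamma$, and take $M$ from Proposition \ref{key}. We may replace $M$ by $kM+k'F$
with $k>0$, so we assume that $M$ is effective. The divisor $-\mu^*M$ is ample on
$\pi'^{-1}(y)$. After passing to a multiple, it is $\pi'$-ample and $\pi'$-generated over a
small analytic neighbourhood $S$ of $y$. We choose $S$ to contain no other point of $\Sigma$
over $\partial$.

Apply Lemma \ref{rescale} to $\pi'^{-1}(S)\to S$ and the divisor $\mu^*M$, with a large integer
$N'$. That is, take the normalized blow-up $S''\to S$ of
\[
J_y=\pi'_*\cO(-\mu^*M)+(t^{N'}).
\]
The lemma gives a morphism $\pi''\colon Z''\to S''$ and a divisor $A''=\sum m_iE''_i$ on
$Z''$, whose support $E''$ is the strict transform of $E$. Let $\psi\colon Z''\to Z$ be the
composite. Near $E''$ we have $A''=\psi^*(M-N'F)$.

As in Step 1, $\psi$ is toric over the points of $\Gamma$, the space $Z''$ has rational
singularities, and $E''\to E$ is a finite bijection. The point of $E''$ over $p\in\Gamma$ is the
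fixed point of the toric chart with cone
\[
\sigma''=\sigma\cap\{\ell_A\ge N\ell_F\}\cap\{\ell_M\ge N'\ell_F\}.
\]
By Lemma \ref{rescale}(3), $S''$ has rational singularities except possibly at one point $y''$.
The fibre of $\pi''$ over $y''$ is the curve $\Gamma''=E''\cap\{t=0\}$. We show that $y''$ is
also a rational singularity.

For $s\ge0$ let $\cI_s=\cO_{Z''}(-\up{sA''})$, and let $\cI_{s+}=\cI_{s+\varepsilon}$ for
$0<\varepsilon\ll1$. Put $D=s(M-N'F)$. We claim that pull-back induces an isomorphism
\begin{equation}\label{compare}
G(D)\xrightarrow{\ \sim\ }\psi_*(\cI_s/\cI_{s+}).
\end{equation}
This is clear away from $\Gamma$. At $p\in\Gamma$ the map is torus equivariant, so it suffices
to compare monomials. Let $\mathbf e_i$ generate the rays of $\sigma$ that correspond to
components of $E$. A monomial with exponent $u$ gives a nonzero element on the left exactly when
$u-\ell_D$ is nonnegative on $\sigma$ and vanishes at some $\mathbf e_i$. The condition on the
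right is the same, with $\sigma''\subset\sigma$ in place of $\sigma$.

Now $\ell_A(\mathbf e_i)>0$, $\ell_M(\mathbf e_i)>0$ and $\ell_F(\mathbf e_i)=0$. So for every
$v\in\sigma$ we have $v+\lambda\mathbf e_i\in\sigma''$ for $\lambda\gg0$. Hence a linear function
that vanishes at $\mathbf e_i$ and is nonnegative on $\sigma''$ is nonnegative on $\sigma$. This
proves \eqref{compare}.

By \eqref{compare} and Proposition \ref{key}, the reduction of $\cI_s/\cI_{s+}$ modulo $t$ has no
$H^1$, for every $s\ge0$. Let $\mathfrak m$ be the maximal ideal of $y''$. The sheaf
$\cO_{Z''}/\mathfrak m^k\cO_{Z''}$ is a quotient of $\cO_{Z''}/(\cI_s+(t^k))$ for large $s$. It
therefore has a finite filtration whose graded pieces are quotients of these reductions. All
these sheaves are supported on the curve $\Gamma''$, where $H^1$ is right exact and higher
cohomology vanishes. Thus
\[
H^j(\cO_{Z''}/\mathfrak m^k\cO_{Z''})=0\qquad(j>0,\ k>0).
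\]
By the theorem on formal functions, $R^j\pi''_*\cO_{Z''}$ vanishes at $y''$ for $j>0$. Since
$S''$ is normal and $Z''$ has rational singularities, $S''$ has rational singularities.

\subsection*{Step 3: algebraization}
Let $W_y$ be the $\mu$-exceptional part of $\mu^*M$. Its components are complete surfaces lying
over $\Gamma$, so $W_y$ is an effective algebraic Weil divisor on $Z'$. It is torus invariant
over each toric chart. The $W_y$ for different $y$ lie over disjoint curves. Put
$\mathfrak w=\pi'_*\cO_{Z'}(-\sum_yW_y)$, an algebraic ideal sheaf on $X'$.

By Lemma \ref{rescale}(2), near $\pi'^{-1}(y)$ we have $\mu^*M=W_y+\sum m_iE'_i$. Also
$W_y\le N'\mu^*F$. Hence $J_y\subset\mathfrak w$ near $y$. The two ideals agree on a punctured
neighbourhood of $y$. Indeed, where $t\ne0$ both are the unit ideal. At the other points with
$t=0$, the morphism $\pi'$ is an isomorphism, $E'$ is absent, and both ideals equal $\cO(-W_y)$.

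So $J_y$ has finite colength in $\mathfrak w$ at $y$. Consequently there is an algebraic ideal
sheaf $\mathcal J\subset\mathfrak w$ that has analytic stalk $J_y$ at each $y$ and equals
$\mathfrak w$ elsewhere. Let $Y\to X'$ be its normalized blow-up. Its centre lies over
$X\setminus U$.

Over each $y$, the variety $Y$ is analytically isomorphic to $S''$, so it has rational
singularities by Step 2. At any other point of the centre, $X'\cong Z'$ is locally toric and
$\mathcal J$ is a monomial ideal, so $Y$ is locally toric over that point. Everywhere else
$Y\to X'$ is an isomorphism, and $X'$ has rational singularities by Step 1. Thus $Y$ has rational
singularities, and $Y\to X$ is projective and an isomorphism over $U$. \qed

\end{document}
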